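\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\va}{{\boldsymbol\alpha}}
\newcommand{\vp}{{\boldsymbol\pi}}
\newcommand{\SU}{\widetilde{SU}(1,1)}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title[The unitary dual of current groups]{The unitary dual of the current groups of $SU(1,1)$ and of other simple Lie groups}
\author{Claude}
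\date{Autonomous unpublished manuscript}

\begin{abstract}
Floreani, Jansen and Wagner attach to a measure $\alpha$ a Fock representation of the $su(1,1)$ current algebra, which has models built on Gamma random measures and on Pascal point processes. We integrate it to a representation $U_\alpha$ of the current group and prove a converse: every irreducible unitary representation of that group is, in a unique way, the tensor product of $U_{\alpha_+}\otimes\overline{U_{\alpha_-}}$, with $\alpha_\pm$ atomless, and of countably many point evaluations that obey an explicit summability condition. We assume no vacuum, factorizability, positivity of energy or smoothness. More generally, for every compact space $X$ and every simply connected simple Lie group $G$, we determine the unitary dual of $C(X,G)_0$ in terms of that of $G$, and we show that all factor representations are of type I. If $G$ is compact or has property (T), only finite tensor products of point evaluations occur.

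\medskip
\noindent\emph{MSC2020:} 22E66; 81R10; 22D10; 60G57

\medskip
\noindent\emph{Keywords:} current groups; unitary dual; continuous tensor products; Gelfand pairs; Gamma random measure; property (T)
\end{abstract}

\maketitle

\section{Introduction}

In the algebraic approach to interacting particle systems, one expresses a Markov generator through a Lie algebra and then varies the representation. It is therefore useful to know which representations exist. For a lattice model with finitely many sites, this is a question about a single site. For a model in the continuum it may be hopeless. The canonical commutation relations, for example, have a vast supply of irreducible representations besides the Fock representation \cite{GW}.

Take the algebra $su(1,1)$, which underlies the symmetric inclusion process, and let $G$ be the universal cover of $SU(1,1)$. For a finite set of sites $X$, the irreducible unitary representations of $G^X$ are the products
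\begin{equation}\label{eq:finite}
	g\mapsto\bigotimes_{x\in X}\pi_x\bigl(g(x)\bigr)
\end{equation}
of irreducible representations $\pi_x$ of $G$. For a general measure space $(X,\alpha)$, Floreani, Jansen and Wagner \cite{FJW} constructed a Fock representation of the $su(1,1)$ current algebra in three equivalent forms, on an extended Fock space and on the $L^2$-spaces of a Gamma random measure and of a Pascal point process. They expected it to come from a representation $U_\alpha$ of the group of $G$-valued functions on $X$.

What else is there? We show that the representations $U_\alpha$ and their complex conjugates are the only new building blocks in the continuum. Every irreducible representation of the current group has the form
\begin{equation}\label{eq:list}
	g\mapsto U_{\alpha_+}(g)\otimes\overline{U_{\alpha_-}(g)}\otimes\bigotimes_{x}\pi_x\bigl(g(x)\bigr)
\end{equation}
with two finite atomless measures $\alpha_\pm$ and countably many non-trivial $\pi_x$. We determine exactly which families $(\pi_x)$ occur, and we prove that the data are unique (Theorem~\ref{thm:su11}). The existence theorems of \cite{FJW} thus become part of a complete classification, in which the $U_\alpha$ are precisely the representations of positive energy (Corollary~\ref{cor:positive}).

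The classification extends to every simply connected simple Lie group $G$. It holds for all strongly continuous representations of the identity component $C(X,G)_0$ of the group of continuous maps on an arbitrary compact space (Theorem~\ref{thm:general}). The list involves two measures for $su(n,1)$, one measure for $so(n,1)$ with $n\geq3$, and no measure otherwise.

The representations in the list have a long history. Araki \cite{Araki} described factorizable representations by cocycles; see also Guichardet \cite{Gui}. Vershik, Gelfand and Graev \cite{VGG73,VGG74} found irreducible continuous tensor products for $SL(2,\R)$, $SO(n,1)$ and $SU(n,1)$. Berezin \cite{Ber} treated the universal cover of $SU(n,1)$, and Delorme \cite{Del} gave general criteria for irreducibility. We include short proofs of existence and irreducibility, but we claim no novelty for them. Our contribution is that the list is \emph{exhaustive}.

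The earlier classification theorems that we know of restrict either the representation or the target group. Besides the factorizable case, they cover highest weight modules (Jakobsen and Kac \cite{JK}) and norm continuous representations. For compact semisimple $G$, Neeb and Sepp\"anen \cite{NS} proved that the \emph{norm continuous} irreducible representations of $C(X,G)_0$ are finite products of the form \eqref{eq:finite}, and Janssens and Neeb \cite{JN} did the same for smooth currents. Corollary~\ref{cor:T} removes norm continuity from the first of these theorems. For non-compact simple $G$, norm continuity would leave only the trivial representation. Solecki \cite{Sol} classified the strongly continuous representations of $L^0(\mu,\mathbb T)$, and of $C(X,\mathbb T)$ for zero-dimensional compact metrizable $X$, where the target $\mathbb T$ is the circle.

The proof has three parts. First, a factorization theorem of Maurey \cite{Mau} lets us extend a representation from continuous to measurable currents. Solecki used factorization theorems for the same purpose in the abelian case. Second, on every set of small measure, the currents with values in the subgroup $K\subset G$ of a Cartan decomposition have a joint eigenvector. So a substitute for the vacuum exists locally, although none was assumed. Gelfand's trick shows that its expectation functional factorizes, in the spirit of the multiplicativity theorems for spherical functions of infinite-dimensional groups \cite{Ols}. Third, away from atoms, the logarithm of this functional solves a mean value equation on $G$. Equations of this kind appear in the work of Faraut and Harzallah \cite{FH}, and they have very few solutions.

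Section~\ref{sec:prelim} fixes notation and lists the results that we quote. The theorems are stated in Section~\ref{sec:results}. Section~\ref{sec:univariate} contains two lemmas on the group $G$ itself, and Section~\ref{sec:proofs} contains the proofs of the theorems.

\section{Preliminaries}\label{sec:prelim}

All representations are unitary and strongly continuous. Scalar products are antilinear in the first argument, and $\Log$ is the principal logarithm. A \emph{factor representation} is one whose von Neumann algebra has trivial center. If a factor representation contains an irreducible representation, then it is a multiple of it.

\subsection{The universal cover of \texorpdfstring{$SU(1,1)$}{SU(1,1)}}\label{sec:su11}
We use the matrices
\[
	k^+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\quad
	k^-=\begin{pmatrix}0&0\\-1&0\end{pmatrix},\quad
	k^0=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},
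\]
which are conjugate to those in \cite{FJW}. The universal cover $\SU$ has global coordinates
\[
	\gamma(\xi,\theta)=\exp(\xi k^+-\overline\xi k^-)\exp(2\ii\theta k^0),\qquad \xi\in\C,\ \theta\in\R.
\]
We recall some facts on its irreducible representations $\pi$ from \cite{Puk}. The operator $k^0$ has an orthonormal basis of smooth eigenvectors. Its eigenvalues are simple and lie in one coset of $\Z$. The Casimir operator $(k^0)^2-\frac12(k^+k^-+k^-k^+)$ is a scalar $C_\pi$, so a unit eigenvector $v$ with eigenvalue $m$ satisfies
\begin{equation}\label{eq:norms}
	\|k^+v\|^2+\|k^-v\|^2=2(m^2-C_\pi),\qquad \|k^+v\|^2-\|k^-v\|^2=2m.
\end{equation}
Let $m_\pi$ be an eigenvalue of least modulus, and set
\[
	E(\pi)=2(m_\pi^2-C_\pi).
\]
By \eqref{eq:norms}, $E(\pi)\geq0$, with equality only for the trivial representation. The non-trivial irreducible representations in which $k^0$ is bounded below are the representations $D_a$ with lowest weight $a/2>0$. They have $E(D_a)=a$.

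\subsection{Simple Lie groups}\label{sec:simple}
Throughout, $G$ is a connected, simply connected Lie group whose real Lie algebra $\mathfrak g$ is simple. Compact groups are allowed. We distinguish three cases:
\[
	\text{(U) } \mathfrak g\cong su(n,1),\ n\geq1;\qquad
	\text{(O) } \mathfrak g\cong so(n,1),\ n\geq3;\qquad
	\text{(T) all others.}
\]
Let $\vartheta$ be a Cartan involution, $\mathfrak g=\mathfrak k\oplus\mathfrak p$ the Cartan decomposition, $K$ the connected subgroup with Lie algebra $\mathfrak k$, and $\mathfrak a\subset\mathfrak p$ a maximal abelian subspace. Standard structure theory \cite{Kna} gives
\[
	G=K\exp(\mathfrak a)K,\qquad K=K_s\times\exp(\R J),
\]
where $K_s$ is compact and semisimple, or trivial, and $J$ spans the center of $\mathfrak k$. If that center is zero, as in case (O), then $J=0$. We scale $J$ so that $\zeta=\exp J$ is central in $G$. Integrals $\int\dd k$ refer to the Haar probability measure of the compact group $K/\la\zeta\ra$.

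We now define $r$ functions $\psi_1,\ldots,\psi_r$ on $G$, with $r=2,1,0$ in the three cases.

In case (U), the image $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SU(n,1)$ of $\gamma\in G$, with $d\in\C$, acts on the unit ball of $\C^n$ by $\gamma z=(az+b)/(cz+d)$. The group $K$ is the stabilizer of $0$. Let $\ell(\gamma,z)$ be the continuous logarithm of $cz+d$ with $\ell(e,z)=0$, and let $\ell(\gamma)=\ell(\gamma,0)$. Then
\begin{align}
	\ell(\gamma\gamma',z)&=\ell(\gamma,\gamma'z)+\ell(\gamma',z),\label{eq:cocycle}\\
	\ell(\gamma^{-1}\gamma')&=\overline{\ell(\gamma)}+\ell(\gamma')+\Log\bigl(1-\la\gamma0,\gamma'0\ra\bigr).\label{eq:kernel}
\end{align}
Indeed, the exponentiated identities follow by multiplying matrices, and both sides are continuous and vanish at $\gamma=\gamma'=e$. We set $\psi_1=\ell$ and $\psi_2=\overline\ell$. For $n=1$ we have $\ell(\gamma(\xi,\theta))=\log\cosh|\xi|-\ii\theta$.

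In case (O), $G/K$ is the real hyperbolic space with base point $o$. We set
\[
	\psi_1(\gamma)=\int_0^{\mathrm{dist}(o,\gamma o)}(\sinh s)^{1-n}\int_0^s(\sinh t)^{n-1}\,\dd t\,\dd s.
\]
This is the radial solution of $\Delta\psi_1=1$ with $\psi_1(o)=0$.

\subsection{Current groups}
For a measurable space $X$, let $B(X,G)$ be the group of measurable maps $X\to G$ with relatively compact range. For a compact Hausdorff space $X$, always equipped with its Borel sets, let $C(X,G)_0$ be the identity component of the group of continuous maps. Both groups carry the topology of uniform convergence for a left-invariant Riemannian metric on $G$. The \emph{simple} currents, which take finitely many values, are dense in $B(X,G)$. We write $\gamma_A$ for the current that equals $\gamma$ on $A$ and $e$ elsewhere. A sequence of currents is \emph{bounded} if all its values lie in one compact set.

\begin{definition}
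A representation $U$ of $B(X,G)$ is \emph{normal} if $U(g_n)\to1$ strongly for every bounded sequence with $g_n\to e$ pointwise. Given a finite measure $\nu$, it is \emph{$\nu$-continuous} if the same holds for every bounded sequence with $g_n\to e$ $\nu$-almost everywhere.
\end{definition}

Normality plays the role of countable additivity. It is not assumed for representations of $C(X,G)_0$.

\subsection{Results that we quote}\label{sec:quoted}
Besides the basic theory of von Neumann algebras and of positive definite functions, we use the following.

\begin{enumerate}[(Q1)]
\item Let $X$ be compact Hausdorff, let $\mathbb P$ be a probability measure, and let $T:C(X,\R)\to L^0(\mathbb P)$ be linear and continuous for convergence in probability. Then there is a Radon probability measure $\nu$ on $X$ such that $\int f_n^2\,\dd\nu\to0$ implies $Tf_n\to0$ in probability. This is due to Maurey \cite{Mau}. After a change of density, $T$ is bounded into $L^2$, and the Grothendieck--Pietsch theorem provides $\nu$.
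\item Every factor representation of $G$ is a multiple of an irreducible one \cite{HC}.
\item In case (T), $G$ has property (T) \cite[Section 3.5]{BHV}. This means that there is a \emph{Kazhdan pair} $(Q,\eps)$, with $Q$ compact and $\eps>0$: a representation $\pi$ that has a unit vector $v$ with $\sup_{\gamma\in Q}\|\pi(\gamma)v-v\|<\eps$ has a non-zero invariant vector. It follows that every continuous real function of conditionally negative type on $G$ is bounded \cite[Chapter 2]{BHV}.
\item In case (O), the radial solution of $\Delta\phi_s=-s\phi_s$, $\phi_s(o)=1$, is a positive definite function on $G$ for every $s\geq0$ \cite{FH,Kos}.
\item For a group of unitary operators, the projection of a vector onto the space of fixed vectors lies in the closed convex hull of its orbit \cite{AB}.
\item A local homomorphism defined on a connected identity neighborhood of a connected, locally path connected, simply connected topological group extends to a homomorphism \cite[Chapter II]{Che}.
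\end{enumerate}

\section{Main results}\label{sec:results}

In Sections~\ref{sec:res-group}--\ref{sec:res-prob}, $G=\SU$ and $X$ is a standard Borel space.

\subsection{From the current algebra to the current group}\label{sec:res-group}
Let $\alpha$ be a $\sigma$-finite measure on $X$, and let $\mathcal C$ be the algebra of bounded measurable functions that vanish outside a set of finite measure. Let $k^\pm(\varphi),k^0(\varphi)$, for $\varphi\in\mathcal C$, be the operators of \cite[Theorem 3.2]{FJW} on the extended Fock space $\mathfrak F_\alpha$, with vacuum $\Psi$. Every $g\in B(X,G)$ with $\alpha(g\neq e)<\infty$ equals $\gamma(\xi,\theta)$ for unique $\xi,\theta\in\mathcal C$ with $\theta$ real. Set
\[
	U_\alpha(g)=\exp\bigl(k^+(\xi)-k^-(\xi)\bigr)\exp\bigl(2\ii k^0(\theta)\bigr).
\]

\begin{prop}\label{prop:group}
The map $U_\alpha$ is a homomorphism on the group of these currents. It acts irreducibly on $\mathfrak F_\alpha$, and $\la\Psi,U_\alpha(g)\Psi\ra=\exp(-\int\ell(g(x))\,\alpha(\dd x))$.
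\end{prop}

This is a short consequence of the formulas in \cite{FJW}. When $X$ is a single point of mass $a>0$, we obtain $U_\alpha\cong D_a$.

\subsection{The unitary dual}
Let $\alpha_+,\alpha_-$ be finite atomless measures on $X$, possibly zero. Let $(\pi_x)_{x\in X}$ be irreducible representations of $G$ with
\begin{equation}\label{eq:summable}
	\sum_{x\in X}E(\pi_x)<\infty.
\end{equation}
Only countably many $\pi_x$ are then non-trivial. We form their tensor product along unit eigenvectors of $k^0$ with eigenvalues $m_{\pi_x}$.

\begin{theorem}\label{thm:su11}
Let $G=\SU$ and let $X$ be a standard Borel space.
\begin{enumerate}[(a)]
\item For all such data, \eqref{eq:list} is an irreducible normal representation of $B(X,G)$.
\item Two of these representations are equivalent if and only if they have the same $\alpha_+$, the same $\alpha_-$, and equivalent $\pi_x$ for every $x$.
\item Every normal factor representation of $B(X,G)$ is a multiple of one of them. In particular, every irreducible normal representation is in the list.
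\end{enumerate}
\end{theorem}

\subsection{Positive energy and probabilistic models}\label{sec:res-prob}
We say that a representation $U$ has \emph{positive energy} if the self-adjoint operator $H$ defined by $U(\gamma(0,\theta)_X)=\e^{2\ii\theta H}$, $\theta\in\R$, is bounded below.

\begin{cor}\label{cor:positive}
The map $\alpha\mapsto U_\alpha$ is a bijection from the finite measures on $X$ onto the equivalence classes of irreducible normal representations of positive energy.
\end{cor}

Call $U$ \emph{diffuse} if $U(\gamma_{\{x\}})=1$ for all $x$ and $\gamma$. This holds, for instance, if $X=\R^d$ and $U(g)$ does not change when $g$ is modified on a Lebesgue null set. As in \cite{FJW}, let $\rho_\alpha$ be the law of the Gamma random measure with shape measure $\alpha$, and let $\rho_{p,\alpha}$ be the law of the Pascal point process with parameters $p\in(0,1)$ and $\alpha$.

\begin{cor}\label{cor:diffuse}
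The diffuse irreducible normal representations are exactly the $U=U_{\alpha_+}\otimes\overline{U_{\alpha_-}}$ with $\alpha_\pm$ finite and atomless. Each has a model in $L^2(\rho_{\alpha_+}\otimes\rho_{\alpha_-})$ and a model in $L^2(\rho_{p,\alpha_+}\otimes\rho_{p,\alpha_-})$. In both models the constant function $\mathbf 1$ satisfies, for bounded real $\varphi$,
\begin{equation}\label{eq:bilateral}
	\bigl\la\mathbf 1,U\bigl(\e^{\ii\varphi(k^++k^-+2k^0)}\bigr)\mathbf 1\bigr\ra=\mathbb E\bigl[\e^{\ii\mu_+(\varphi)-\ii\mu_-(\varphi)}\bigr],
\end{equation}
where $\mu_\pm$ are independent random measures with laws $\rho_{\alpha_\pm}$. The representation descends to $SU(1,1)$-valued currents if and only if $\alpha_+=\alpha_-$.
\end{cor}

The case $\alpha_+=\alpha_-$ gives the representations of Vershik, Gelfand and Graev \cite{VGG73}. These are therefore the only diffuse irreducible normal representations of the current group of $SL(2,\R)$.

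\subsection{All simple Lie groups and all compact spaces}
Now let $G$ be any group as in Section~\ref{sec:simple}. For a tuple $\va=(\alpha_1,\ldots,\alpha_r)$ of finite measures on $X$, set
\[
	\Phi_\va(g)=\exp\Bigl(-\sum_{j=1}^r\int\psi_j\bigl(g(x)\bigr)\,\alpha_j(\dd x)\Bigr).
\]
By Lemma~\ref{lem:cone} below and Schoenberg's theorem, $\Phi_\va$ is positive definite on simple currents, hence on $B(X,G)$. Let $U_\va$ be the cyclic representation that it defines. In case (T), this is the trivial representation.

\begin{definition}\label{def:admissible}
A family $\vp=(\pi_x)_{x\in X}$ of irreducible representations of $G$ is \emph{admissible} if $\pi_x$ is trivial outside a countable set $S$ and there are unit vectors $v_x$, $x\in S$, all but finitely many of them eigenvectors of $\pi_x(K)$, such that
\begin{equation}\label{eq:admissible}
	\sum_{x\in S}\,\sup_{\gamma\in Q}\bigl|1-\la v_x,\pi_x(\gamma)v_x\ra\bigr|<\infty\quad\text{for every compact }Q\subset G.
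\end{equation}
\end{definition}

It suffices to check \eqref{eq:admissible} for one compact neighborhood $Q$ of $e$. Indeed, by the Cauchy--Schwarz inequality, a positive definite function with $\phi(e)=1$ satisfies $|1-\phi(\gamma\gamma')|\leq2|1-\phi(\gamma)|+2|1-\phi(\gamma')|$. For an admissible family, $U_\vp(g)=\bigotimes_{x\in S}\pi_x(g(x))$ acts on von Neumann's tensor product along $(v_x)$ \cite{vN}. By Lemma~\ref{lem:admissible}, its equivalence class does not depend on the choice of $(v_x)$.

\begin{theorem}\label{thm:general}
Let $X$ be a compact Hausdorff space. Let $\va$ run through the $r$-tuples of finite atomless Radon measures on $X$, and $\vp$ through the admissible families.
\begin{enumerate}[(a)]
\item $U_\va\otimes U_\vp$ is an irreducible representation of $C(X,G)_0$.
\item Two of these representations are equivalent if and only if they have the same $\va$ and equivalent $\pi_x$ for every $x$.
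\item Every factor representation of $C(X,G)_0$ is a multiple of one of them.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:T}
In case (T), the irreducible representations of $C(X,G)_0$ are the finite products $g\mapsto\pi_1(g(x_1))\otimes\cdots\otimes\pi_m(g(x_m))$ with distinct points $x_i$ and irreducible $\pi_i$. If $G$ is compact, they are all finite-dimensional and norm continuous.
\end{cor}

Indeed, by (Q3) and \eqref{eq:admissible}, an admissible family has only finitely many non-trivial members in this case.

\begin{remark}
Theorem~\ref{thm:general} also describes the irreducible representations for connected semisimple target groups. Pull back to the currents of the universal cover, which is a product of simple groups. By part (c), the pull-back is an outer tensor product of representations from the lists for the factors. The theorem covers non-normal representations of $B(X,G)$ as well, because $B(X,G)\cong C(\widehat X,G)_0$, where $\widehat X$ is the Stone space of the $\sigma$-algebra. We do not treat groups of smooth currents, nor the disintegration of representations that are not factorial.
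\end{remark}

\section{The univariate case: two lemmas on \texorpdfstring{$G$}{G}}\label{sec:univariate}

The first lemma governs the diffuse part of a representation, and the second governs its atomic part.

\subsection{A mean value equation}
Consider the following conditions on a continuous function $\psi:G\to\C$.
\begin{enumerate}[(i)]
\item $\psi(e)=0$, $\psi(\gamma^{-1})=\overline{\psi(\gamma)}$, and $\sum_{i,j}\overline{c_i}c_j\psi(\gamma_i^{-1}\gamma_j)\leq0$ whenever $\sum_ic_i=0$.
\item $\psi(k\gamma k')=\psi(k)+\psi(\gamma)+\psi(k')$ for all $k,k'\in K$ and $\gamma\in G$.
\item $\int\psi(\gamma k\gamma'k^{-1})\,\dd k=\psi(\gamma)+\psi(\gamma')$ for all $\gamma,\gamma'\in G$.
\end{enumerate}
Condition (i) implies $\operatorname{Re}\psi\geq0$. Together with (ii), it implies that $\psi|_K$ is a homomorphism into $\ii\R$.

\begin{lemma}\label{lem:cone}
The functions $\psi_1,\ldots,\psi_r$ are linearly independent. A continuous function satisfies \textup{(i)--(iii)} if and only if it equals $\sum_jt_j\psi_j$ with all $t_j\geq0$.
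\end{lemma}

\begin{proof}
\emph{Sufficiency.} In case (U) we use \eqref{eq:kernel}. Property (i) holds for $\ell$ because $-\Log(1-\la z,w\ra)=\sum_{m\geq1}\la z,w\ra^m/m$ is a positive definite kernel. Property (ii) holds because $K$ fixes $0$. Moreover
\[
	\ell(\gamma k\gamma'k^{-1})=\ell(\gamma)+\ell(\gamma')+\Log\bigl(1-\la\gamma^{-1}0,k\gamma'0\ra\bigr).
\]
The last term has mean zero, since $\exp(\R J)$ acts on the ball by all scalar rotations. This proves (iii). The three properties pass to $\overline\ell$. The function $\operatorname{Re}\ell$ is non-zero and vanishes on $K$, while $\operatorname{Im}\ell$ does not vanish on $K$. Hence $\ell$ and $\overline\ell$ are independent.

In case (O), the radial differential equation gives $\psi_1=\lim_{s\downarrow0}(1-\phi_s)/s$, so (i) follows from (Q4). Property (ii) is clear. The function $q\mapsto\int\psi_1(\gamma kq)\,\dd k-\psi_1(\gamma)$ on $G/K$ is radial, has Laplacian $1$ and vanishes at $o$. It therefore equals $\psi_1$, which is (iii).

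\emph{Necessity.} Let $\psi$ satisfy (i)--(iii). In case (T), $s=\sup\operatorname{Re}\psi$ is finite by (Q3), and (iii) gives $2s\leq s$. So $\operatorname{Re}\psi=0$. For each $t>0$, the positive definite function $\e^{-t\psi}$ has modulus one and is thus a character of $G$. As $G$ is perfect, $\psi=0$.

In cases (U) and (O), $K$ is transitive on the spheres around $o$ in $G/K$. Let $u$ be a continuous solution of (ii) and (iii) that vanishes on $K$, viewed as a radial function on $G/K$. Write $A_tu(q)$ for its mean over the sphere of radius $t$ around $q$. Then (iii) reads
\[
	A_tu(q)-u(q)=A_tu(o)-u(o).
\]
Averaging in $t$ shows that $u$ differs by a constant from its convolution with a smooth radial kernel, so $u$ is smooth. Dividing by $t^2$ and letting $t\to0$, we find that $\Delta u$ is constant. If the constant is zero, then $u$ is radial and harmonic, and the maximum principle gives $u=u(o)=0$. Hence such functions $u$ form a space of dimension at most one.

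In case (O), $K$ is compact, so $\psi|_K=0$ and $\psi=t_1\psi_1$. By (i), $t_1\geq0$. In case (U), the continuous homomorphisms $K\to\C$ are the multiples of $\operatorname{Im}\ell|_K$. It follows that $\psi=t_1\ell+t_2\overline\ell$, and the symmetry in (i) makes $t_1,t_2$ real. Let $\omega=\e^{2\pi\ii/3}$, fix a unit vector $z\in\C^n$, and choose $\gamma_j$ with $\gamma_j0=\eps\omega^jz$ for $j=0,1,2$. With $c_j=\omega^{-j}$, Eq.~\eqref{eq:kernel} gives
\[
	0\geq\sum_{i,j}\overline{c_i}c_j\psi(\gamma_i^{-1}\gamma_j)=-9t_1\eps^2+O(\eps^4).
\]
So $t_1\geq0$. The choice $c_j=\omega^j$ gives $t_2\geq0$.
\end{proof}

\subsection{Admissible families}
In cases (U) and (O), a character of $K$ occurs at most once in an irreducible representation of $G$. This classical fact is also the case of Lemma~\ref{lem:gelfand} in which $X$ is one point. The proof of that lemma does not use the present section.

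\begin{lemma}\label{lem:admissible}
The equivalence class of $U_\vp$ does not depend on the vectors in Definition~\ref{def:admissible}. For $G=\SU$, a family is admissible if and only if it satisfies \eqref{eq:summable}, and the $v_x$ may then be taken to be eigenvectors of $k^0$ with eigenvalues $m_{\pi_x}$.
\end{lemma}

\begin{proof}
Let $(v_x)$ and $(v_x')$ be two choices. It is enough to show that $v_x'\in\C v_x$ for all but finitely many $x$. In case (T), all but finitely many $\pi_x$ are trivial. In the other cases, apply \eqref{eq:admissible} to $Q=K_s\exp([0,1]J)$. For all but finitely many $x$, both vectors are eigenvectors of $K$, and both characters are within $1/10$ of $1$ on $Q$. They agree at $\zeta$ by Schur's lemma. Their quotient therefore takes all its values on $Q$, so it is uniformly within $1/5$ of $1$ and must be trivial. Multiplicity one gives the claim.

Now let $G=\SU$. Let $v$ be a unit eigenvector of $k^0$ with eigenvalue $m$ in an irreducible representation $\pi$. Set $\phi=\la v,\pi(\cdot)v\ra$, $Q=\{\gamma(\xi,\theta):|\xi|,|\theta|\leq1\}$, and
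\[
	E(v)=\|k^+v\|^2+\|k^-v\|^2,\qquad\eta=\sup_Q|1-\phi|.
\]
For $Y=\xi k^+-\overline\xi k^-$ we have $\la v,Yv\ra=0$ and $\|Yv\|^2=|\xi|^2E(v)$. Taylor's formula and \eqref{eq:norms} give $\eta\leq\frac12E(v)+2|m|\leq\frac32E(v)$. So \eqref{eq:summable} implies admissibility with the stated vectors.

For the converse, fix a smooth probability density $f$ on $G$ that is supported in $Q$ and invariant under conjugation by $K$. Then $\pi(f)$ commutes with $\pi(K)$, so $\pi(f)v=cv$ with $|1-c|\leq\eta$. For $Y\in\mathfrak g$, the function $f_Y(\gamma)=\partial_tf(\exp(-tY)\gamma)|_{t=0}$ has integral zero. Hence
\[
	|c|\,\|Yv\|=\Bigl\|\int f_Y(\gamma)\bigl(\pi(\gamma)v-v\bigr)\dd\gamma\Bigr\|\leq\|f_Y\|_1\sqrt{2\eta}.
\]
With $Y=k^+-k^-$ we get $E(\pi)\leq E(v)\leq8\|f_Y\|_1^2\,\eta$ whenever $\eta\leq1/2$. So admissibility implies \eqref{eq:summable}.
\end{proof}

\section{Proofs}\label{sec:proofs}

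We first prove Theorem~\ref{thm:general} and then specialize to $\SU$. Up to and including Section~\ref{sec:complete}, $X$ is a compact Hausdorff space and $\nu$ denotes a finite Radon measure. If $\nu$ charges no point of a Borel set $B$, then $B$ has finite partitions into sets of arbitrarily small measure.

\subsection{From continuous to measurable currents}

\begin{prop}\label{prop:extension}
Every cyclic representation of $C(X,G)_0$ extends to a $\nu$-continuous representation of $B(X,G)$ for some $\nu$. Two $\nu$-continuous representations have the same intertwining operators as their restrictions to $C(X,G)_0$.
\end{prop}

In particular, the extension generates the same von Neumann algebra.

\begin{proof}
Choose a basis $Y_1,\ldots,Y_d$ of $\mathfrak g$ such that $\kappa(t)=\exp(t_1Y_1)\cdots\exp(t_dY_d)$ is a homeomorphism from $[-1,1]^d$ onto a neighborhood of $e$. Put $Q_b=\kappa([-b,b]^d)$, and fix $b\in(0,1)$ with $Q_b^{-1}Q_bQ_b\subset Q_1$. Let $U$ be a representation with cyclic unit vector $\Omega$. For $f\in C(X,\R)$, set $V_j(f)=U(\exp(fY_j))$.

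\emph{Step 1: the measure.} The operators $V_j(f)$, for fixed $j$, commute. On the subspace that they generate from $\Omega$, they are multiplication operators in some $L^2(\mathbb P_j)$, with $\Omega$ the constant function $1$. By Stone's theorem, $V_j(tf)=\exp(\ii tT_jf)$ there, for a linear map $T_j$ into $L^0(\mathbb P_j)$. If $f_n\to0$ uniformly, then the characteristic functions of $T_jf_n$ tend to $1$, so $T_j$ is continuous. Let $\nu$ be the sum of the $d$ measures given by (Q1).

Consider the vectors $F$ such that, for every $j$,
\begin{equation}\label{eq:Vcont}
	V_j(f_n)F\to F\quad\text{whenever }\sup_n\|f_n\|_\infty<\infty\text{ and }f_n\to0\ \nu\text{-a.e.}
\end{equation}
They form a closed subspace that contains $\Omega$. For such $F$, the coordinates $\kappa$ show that $U(g_n)F\to F$ for all continuous $Q_1$-valued $g_n$ that tend to $e$ almost everywhere. Apply this to $g_n=h^{-1}\exp(f_nY_j)h$, where $h$ is continuous and $Q_b$-valued and $|f_n|\leq b$. Since $V_j(f_n)=V_j(f_n/m)^m$, we see that $U(h)F$ satisfies \eqref{eq:Vcont}. Every element of $C(X,G)_0$ is a product of such $h$. By cyclicity, \eqref{eq:Vcont} holds for all $F$.

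\emph{Step 2: a local extension.} By Lusin's theorem, a bounded real Borel function $f$ is the almost everywhere limit of continuous $f_n$ with $\|f_n\|_\infty\leq\|f\|_\infty$. By \eqref{eq:Vcont}, the operators $V_j(f_n)$ and their adjoints converge strongly, and the limit is the same for every uniformly bounded sequence that tends to $f$ almost everywhere. Call this unitary limit $V_j(f)$. Property \eqref{eq:Vcont} remains true for Borel functions $f_n$. To see this, choose continuous $f_n'$ with the same bound, with $\|f_n-f_n'\|_{L^1(\nu)}\leq2^{-n}$ and $\|V_j(f_n)F-V_j(f_n')F\|\leq1/n$.

For a $Q_1$-valued Borel current $g=\kappa(f^1,\ldots,f^d)$, set $\tilde U(g)=V_1(f^1)\cdots V_d(f^d)$. Then $U(g_n)\to\tilde U(g)$ strongly for all continuous $Q_1$-valued $g_n$ that tend to $g$ almost everywhere. If $g$ and $h$ are $Q_b$-valued, we approximate both by continuous $Q_b$-valued currents and obtain $\tilde U(gh)=\tilde U(g)\tilde U(h)$.

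\emph{Step 3: the global extension.} The coordinates $\kappa$ show that $B(X,G)$ is locally contractible and that uniformly close loops in it are homotopic. The group is connected, since simple currents are dense. Let $(g_t)$ be a loop based at the identity. The loops $t\mapsto g_t(x)$, $x\in X$, form an equicontinuous family. By the Arzel\`a--Ascoli theorem, there is a Borel partition $A_1,\ldots,A_m$ of $X$ such that the loops with $x\in A_i$ are uniformly close to a single one. So $(g_t)$ is homotopic to a loop of currents that are constant on each $A_i$. These currents form a copy of $G^m$, which is simply connected. Hence $B(X,G)$ is simply connected.

By (Q6), the restriction of $\tilde U$ to the $Q_b$-valued currents extends to a homomorphism on $B(X,G)$, again written $\tilde U$. It agrees with $U$ near the identity of $C(X,G)_0$, and therefore on all of $C(X,G)_0$.

\emph{Step 4: continuity.} A compact set $L\supset Q_b$ is covered by finitely many translates $\gamma_iQ_b$, and each $\gamma_i$ is a product of elements of $Q_b$. So there are Borel maps $q_1,\ldots,q_m:L\to Q_b$ with $\gamma=q_1(\gamma)\cdots q_m(\gamma)$, such that $q_1(\gamma)=\gamma$ and $q_2(\gamma)=\cdots=q_m(\gamma)=e$ on $Q_b$. If $g_n$ is $L$-valued and tends to $e$ almost everywhere, then each $q_i\circ g_n$ tends to $e$ almost everywhere. Step 2 gives $\tilde U(g_n)\to1$.

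The maps $q_i$ also show that the currents $\exp(fY_j)$, with $f$ bounded and Borel, generate $B(X,G)$. The assertion on intertwining operators now follows from Lusin's theorem.
\end{proof}

\subsection{Local vacua}
Let $U$ be a $\nu$-continuous representation of $B(X,G)$. For every vector $F$ and every compact $Q\subset G$, the Borel--Cantelli lemma gives
\begin{equation}\label{eq:small}
	\lim_{\delta\downarrow0}\ \sup\bigl\{\|U(g)F-F\|:\ g(X)\subset Q\cup\{e\},\ \nu(g\neq e)\leq\delta\bigr\}=0.
\end{equation}
For a Borel set $A$, let $\mathcal G_A$ be the group of currents that equal $e$ outside $A$. Let $\mathcal K_A$ be its subgroup of simple $K$-valued currents, and let $M_A=U(\mathcal G_A)''$. The algebras of disjoint sets commute.

A \emph{phase} on a Borel set $B$ is a finite signed measure $\beta$ on $B$ such that
\[
	U(\zeta_A)=\e^{\ii\beta(A)}\quad\text{for all Borel sets }A\subset B,
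\]
and such that $\beta=0$ in cases (O) and (T). Fix a phase. For $k=k_s\exp(\theta J)\in\mathcal K_B$, set
\[
	\chi(k)=\exp\Bigl(\ii\int\theta\,\dd\beta\Bigr),\qquad W(k)=\overline{\chi(k)}\,U(k).
\]
Then $W$ is a representation of $\mathcal K_B$ that is trivial on $\la\zeta\ra$-valued currents. For $A\subset B$, let $P_A\in M_A$ be the projection onto the vectors fixed by $W(\mathcal K_A)$. Clearly $P_A\geq P_B$.

\begin{lemma}\label{lem:gelfand}
For every Borel set $A\subset B$, the algebra $P_AM_AP_A$ is commutative.
\end{lemma}

\begin{proof}
In case (U), let $\tau$ be the anti-automorphism of $G$ that lifts matrix transposition, and choose $\mathfrak a$ to consist of real symmetric matrices. Then $\tau$ preserves $K_s$ and fixes the diagonal matrix $J$. In the other cases, let $\tau(\gamma)=\vartheta(\gamma)^{-1}$. In all cases $\tau$ fixes $\exp\mathfrak a$ pointwise and preserves $K$, and $\chi\circ\tau=\chi$.

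Write $P=P_A$. A simple current $g\in\mathcal G_A$ can be written as $kak'$, with $k,k'\in\mathcal K_A$ and $a$ taking values in $\exp\mathfrak a$. Therefore
\begin{equation}\label{eq:tau}
	PU(g)P=\chi(k)\chi(k')\,PU(a)P=PU(\tau g)P.
\end{equation}
The representation $W'(k)=W(\tau k)^*$ of $\mathcal K_A$ has the same fixed vectors as $W$. Let $u,v$ be in the range of $P$ and let $g,h\in\mathcal G_A$ be simple. Applying \eqref{eq:tau} to $gkh$, we get
\[
	\la u,U(g)W(k)U(h)v\ra=\la W'(k)U(\tau h)^*u,U(\tau g)v\ra\qquad(k\in\mathcal K_A).
\]
Take convex combinations over $k$, and apply (Q5) to $W\oplus W'$ and the vector $(U(h)v,U(\tau h)^*u)$. Using \eqref{eq:tau} once more, we obtain
\[
	PU(g)PU(h)P=PU(\tau h)PU(\tau g)P=PU(h)PU(g)P.
\]
The operators $U(g)$ with $g$ simple span a weakly dense subspace of $M_A$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:log}
Suppose that $\nu$ charges no point of $B$. Let $\Omega$ be a unit vector in the range of $P_B$. Suppose that $\Phi=\la\Omega,U(\cdot)\Omega\ra$ satisfies
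\begin{equation}\label{eq:factor}
	\Phi(gh)=\Phi(g)\Phi(h)\quad\text{for }g\in\mathcal G_A,\ h\in\mathcal G_{B\setminus A},\ A\subset B.
\end{equation}
\begin{enumerate}[(a)]
\item For each $\gamma\in G$ there is a unique complex measure $A\mapsto\lambda_A(\gamma)$ on $B$, absolutely continuous with respect to $\nu$, such that $\Phi(\gamma_A)=\exp(-\lambda_A(\gamma))$.
\item Each function $\lambda_A$ is continuous and satisfies \textup{(i)} and \textup{(ii)}.
\item If $g,h\in\mathcal G_B$ take the values $\gamma_i,\gamma_i'$ on the sets $A_i$ of a finite partition of $B$, then
\[
	\la\Omega,U(g)P_BU(h)\Omega\ra=\exp\Bigl(-\sum_i\int\lambda_{A_i}(\gamma_ik\gamma_i'k^{-1})\,\dd k\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An absolutely continuous measure on $B$ with values in $2\pi\ii\Z$ vanishes on sets of small measure, hence everywhere. This gives uniqueness.

Let $L\subset G$ be compact. By \eqref{eq:small}, there is a $\delta>0$ such that $|1-\Phi(\gamma_A)|\leq1/2$ for $\gamma\in L$ and $\nu(A)\leq\delta$. By \eqref{eq:factor}, the set function $A\mapsto-\Log\Phi(\gamma_A)$ is additive on the subsets of any set of measure at most $\delta$. Partition $B$ into finitely many such sets and add up. We obtain an additive set function $\lambda_A(\gamma)$ that is bounded and tends to zero with $\nu(A)$, both uniformly in $\gamma\in L$. So it is a measure, and its total variation is bounded uniformly in $\gamma\in L$. In particular, for finite partitions $\mathcal P$ of $B$,
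\begin{equation}\label{eq:squares}
	\sup_{\gamma\in L}\sum_{C\in\mathcal P}|\lambda_C(\gamma)|^2\to0\quad\text{as }\max_{C\in\mathcal P}\nu(C)\to0.
\end{equation}

(b) Continuity follows from the construction. Since $\Omega$ is an eigenvector of $U(\mathcal K_B)$, uniqueness in (a) gives (ii). It also gives $\lambda_A(e)=0$ and $\lambda_A(\gamma^{-1})=\overline{\lambda_A(\gamma)}$. By \eqref{eq:squares}, $\lambda_A(\gamma)$ is the limit of $\sum_C(1-\Phi(\gamma_C))$ along finer and finer partitions of $A$. Each function $\gamma\mapsto\Phi(\gamma_C)$ is positive definite, so the inequality in (i) holds.

(c) Let $\mathcal P$ be a finite partition of $B$ that refines $(A_i)$. Let $P_{\mathcal P}$ be the average of $W$ over the compact group $(K/\la\zeta\ra)^{\mathcal P}$. These projections decrease strongly to $P_B$ along the net of partitions. For $k\in\mathcal K_B$ we have $\la\Omega,U(g)W(k)U(h)\Omega\ra=\Phi(gkhk^{-1})$. By \eqref{eq:factor},
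\[
	\la\Omega,U(g)P_{\mathcal P}U(h)\Omega\ra=\prod_i\ \prod_{C\in\mathcal P,\,C\subset A_i}\int\exp\bigl(-\lambda_C(\gamma_ik\gamma_i'k^{-1})\bigr)\,\dd k.
\]
The arguments of $\lambda_C$ stay in a fixed compact set. For fine partitions, each factor is thus $\exp(-\int\lambda_C\,\dd k+O(\int|\lambda_C|^2\,\dd k))$. By \eqref{eq:squares}, the sum of the error terms tends to zero.
\end{proof}

\subsection{Irreducibility and uniqueness. Proof of Theorem~\ref{thm:general}(a) and (b)}\label{sec:irred}
By dominated convergence in the matrix coefficients, $U_\va$ is continuous for the measure $\sum_j\alpha_j$. In the same way, \eqref{eq:admissible} shows that $U_\vp$ is continuous for any finite measure that charges every point of $S$. So any two representations in the list are $\nu$-continuous for a common $\nu$. By Proposition~\ref{prop:extension}, we may work with $B(X,G)$.

Let $\Omega$ be the cyclic vector of $U_\va$. Since $|\Phi_\va|=1$ on $\mathcal K_X$, it is an eigenvector of $U_\va(\mathcal K_X)$, and the central elements $\zeta_A$ act as scalars. Define $\beta$ by $\ii\beta=-\sum_j\psi_j(\zeta)\alpha_j$. Then $\beta$ is a phase on $X$, and $P_X\Omega=\Omega$. Lemma~\ref{lem:log} applies with the measure $\sum_j\alpha_j$ and with $\lambda_A=\sum_j\alpha_j(A)\psi_j$. Together with property (iii), it gives
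\[
	\la\Omega,U_\va(g)P_XU_\va(h)\Omega\ra=\Phi_\va(g)\Phi_\va(h)
\]
for all simple $g,h$. Hence $P_X$ is the projection onto $\C\Omega$. An operator in the commutant commutes with $P_X$, so it has the cyclic vector $\Omega$ as an eigenvector and is a scalar. Thus $U_\va$ is irreducible.

The von Neumann algebra of $U_\vp$ contains all bounded operators on each tensor factor. It therefore contains the projection onto $\bigotimes_xv_x$, and this vector is cyclic. So $U_\vp$ is irreducible too. Now $B(X,G)=\mathcal G_{X\setminus S}\times\mathcal G_S$, and $S$ is a null set for each $\alpha_j$. Hence $U_\va\otimes U_\vp$ is an outer tensor product of irreducible representations. This proves (a).

The ``if'' part of (b) is in Lemma~\ref{lem:admissible}. Conversely, suppose that $U_\va\otimes U_\vp\cong U_{\va'}\otimes U_{\vp'}$. Restriction to $\mathcal G_{\{x\}}$ gives $\pi_x\cong\pi_x'$. Restriction to $\mathcal G_{X\setminus(S\cup S')}$ gives $U_\va\cong U_{\va'}$. The scalars by which $\zeta_A$ acts agree, so the atomless measure $\beta-\beta'$ takes values in $2\pi\Z$ and vanishes. The equivalence then carries $P_X$ to $P_X'$, and so $\Omega$ to a multiple of $\Omega'$. Thus $\Phi_\va=\Phi_{\va'}$. Uniqueness in Lemma~\ref{lem:log}(a), for the measure $\sum_j(\alpha_j+\alpha_j')$, and linear independence of the $\psi_j$ give $\va=\va'$. \qed

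\subsection{Completeness. Proof of Theorem~\ref{thm:general}(c)}\label{sec:complete}
Let $U$ be a factor representation. It suffices to find a subrepresentation that belongs to the list, so we may assume that $U$ is cyclic. By Proposition~\ref{prop:extension}, $U$ extends to a $\nu$-continuous representation of $B(X,G)$, and $M_X$ is a factor. The center of $M_A$ commutes with $M_A$ and with $M_{X\setminus A}$, which together generate $M_X$. Hence every $M_A$ is a factor, and every $U(\zeta_A)$ is a scalar.

\emph{Step 1: every small set carries a vacuum.} Fix a compact neighborhood $Q$ of $e$ that contains $K_s\exp([0,1]J)$, and fix $0<\eps\leq1/10$. In case (T), choose them so that $(Q,\eps)$ is a Kazhdan pair. Fix a unit vector $F$. By \eqref{eq:small}, there is a $\delta>0$ such that for every Borel set $B$ with $\nu(B)\leq\delta$,
\begin{equation}\label{eq:almost}
	\|U(g)F-F\|<\eps\quad\text{for all $Q$-valued }g\in\mathcal G_B.
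\end{equation}
Let $B$ be such a set. For $A\subset B$, the scalar $U(\zeta_A)$ is within $\eps$ of $1$. Its principal argument $\beta(A)$ is additive in $A$, is bounded by $2\eps$, and tends to zero with $\nu(A)$. So $\beta$ is a signed measure of total variation at most $4\eps$. In case (O) we have $\zeta=e$. In case (T), the representation $\gamma\mapsto U(\gamma_A)$ has a non-zero invariant vector by \eqref{eq:almost}. In both cases the scalar $U(\zeta_A)$ equals $1$, and $\beta=0$. Thus $\beta$ is a phase on $B$.

Every $k\in\mathcal K_B$ differs by a $\la\zeta\ra$-valued current from a current $k_s\exp(\theta J)$ with $0\leq\theta\leq1$. Hence $\|W(k)F-F\|\leq\eps+4\eps\leq1/2$ for \emph{all} $k\in\mathcal K_B$. By (Q5), $\|P_BF-F\|\leq1/2$, so $P_B\neq0$. Choose a unit vector $\Omega$ in its range, and put $\Phi=\la\Omega,U(\cdot)\Omega\ra$.

\emph{Step 2: the vacuum functional factorizes.} Let $A\subset B$. The algebra $P_AM_AP_A$ is a factor on the range of $P_A$, and it is commutative by Lemma~\ref{lem:gelfand}. So it equals $\C P_A$, that is,
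\begin{equation}\label{eq:spherical}
	P_AU(g)P_A=\Phi(g)P_A\qquad(g\in\mathcal G_A).
\end{equation}
For $h\in\mathcal G_{B\setminus A}$, the operator $U(h)$ commutes with $P_A$. Thus
\[
	\Phi(gh)=\la\Omega,P_AU(g)P_AU(h)\Omega\ra=\Phi(g)\Phi(h),
\]
which is \eqref{eq:factor}. By \eqref{eq:spherical}, $P_A$ acts on the closure of $M_A\Omega$ as the projection onto $\C\Omega$. So $\mathcal G_A$ acts irreducibly on that subspace. Since $M_A$ is a factor, $U|_{\mathcal G_A}$ is a multiple of this irreducible representation, which is the cyclic representation defined by $\Phi|_{\mathcal G_A}$.

\emph{Step 3: small sets without atoms.} Suppose that $\nu$ charges no point of $B$. By \eqref{eq:spherical} for $B$, we have $\la\Omega,U(\gamma_A)P_BU(\gamma'_A)\Omega\ra=\Phi(\gamma_A)\Phi(\gamma_A')$. By Lemma~\ref{lem:log}(c), the absolutely continuous measure
\[
	A\mapsto\int\lambda_A(\gamma k\gamma'k^{-1})\,\dd k-\lambda_A(\gamma)-\lambda_A(\gamma')
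\]
takes values in $2\pi\ii\Z$, so it vanishes. Thus $\lambda_A$ satisfies (i)--(iii), and Lemma~\ref{lem:cone} gives
\[
	\lambda_A=\sum_{j=1}^r\alpha_j(A)\psi_j\quad\text{with }\alpha_j(A)\geq0.
\]
By linear independence, $\alpha_j(A)$ is a fixed linear combination of finitely many values $\lambda_A(\gamma)$. So $\alpha_j$ is a finite measure on $B$ that is absolutely continuous with respect to $\nu$. It is therefore Radon and atomless. We have $\Phi=\Phi_\va$ on the simple currents in $\mathcal G_B$, and by continuity on all of $\mathcal G_B$. Hence $U|_{\mathcal G_B}$ is a multiple of $U_\va$.

\emph{Step 4: small sets of atoms.} Suppose that $B$ is countable. By Step 2 with $A=\{x\}$, we have $\phi_x(\gamma):=\Phi(\gamma_{\{x\}})=\la v_x,\pi_x(\gamma)v_x\ra$, where $\pi_x$ is irreducible and $v_x$ is a unit eigenvector of $\pi_x(K)$. By \eqref{eq:factor} and $\nu$-continuity, $\Phi(g)=\prod_{x\in B}\phi_x(g(x))$ on $\mathcal G_B$.

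By \eqref{eq:small}, we can remove finitely many points from $B$ to get a set $B'$ such that $|1-\Phi(g)|\leq1/2$ for all $Q$-valued $g\in\mathcal G_{B'}$. On these currents, $\Log\Phi$ is additive over disjoint supports and bounded by $\log2$. For any choice of $\gamma_x\in Q$, all finite subsums of $\sum_{x\in B'}\Log\phi_x(\gamma_x)$ therefore have modulus at most $\log2$. Splitting according to the signs of the real and imaginary parts, we get
\[
	\sum_{x\in B'}|1-\phi_x(\gamma_x)|\leq2\sum_{x\in B'}|\Log\phi_x(\gamma_x)|\leq8\log2.
\]
This proves \eqref{eq:admissible}. So $(\pi_x)_{x\in B}$ is admissible, and $U|_{\mathcal G_B}$ is a multiple of the corresponding $U_\vp$.

\emph{Step 5: conclusion.} Partition $X$ into finitely many single points, one countable set of measure at most $\delta$, and finitely many sets of measure at most $\delta$ in which $\nu$ charges no point. For a single point $x$, the restriction $U|_{\mathcal G_{\{x\}}}$ is a factor representation of $G$. By (Q2), it is a multiple of an irreducible $\pi_x$. The other sets are covered by Steps 3 and 4. So $M_X$ is generated by finitely many commuting type I factors, and $U$ is a multiple of the outer tensor product of the corresponding irreducible representations. Adding the measures and uniting the families, we see that this product is of the form $U_\va\otimes U_\vp$. \qed

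\subsection{The Fock representations. Proof of Proposition~\ref{prop:group} and Theorem~\ref{thm:su11}}
From now on, $G=\SU$ and $X$ is a standard Borel space. The exponential vectors $\mathcal E_z=(z^{\otimes n})_{n\geq0}$, with $z\in\mathcal C$ and $\sup|z|<1$, are total in $\mathfrak F_\alpha$ \cite[Section 3.1]{FJW}.

\begin{proof}[Proof of Proposition~\ref{prop:group}]
Write $\xi=u|\xi|$ with $|u|=1$. For $\gamma=\gamma(\xi,\theta)$ we have
\[
	\gamma z=\frac{\e^{2\ii\theta}z+u\tanh|\xi|}{1+\e^{2\ii\theta}z\overline u\tanh|\xi|},\qquad
	\ell(\gamma,z)=-\ii\theta+\Log\bigl(\cosh|\xi|+\e^{2\ii\theta}z\overline u\sinh|\xi|\bigr).
\]
In this notation, \cite[Theorem 3.3]{FJW} states that
\begin{equation}\label{eq:action}
	U_\alpha(g)\mathcal E_z=\exp\Bigl(-\int\ell\bigl(g(x),z(x)\bigr)\,\alpha(\dd x)\Bigr)\mathcal E_{gz}.
\end{equation}
By \eqref{eq:cocycle}, $U_\alpha(g)U_\alpha(h)$ and $U_\alpha(gh)$ agree on exponential vectors, so they are equal. Taking $z=0$ in \eqref{eq:action} gives the vacuum expectation. It also shows that $\Psi=\mathcal E_0$ is cyclic, because every $z$ is of the form $g0$.

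The operator $\e^{-\ii\int\theta\,\dd\alpha}U_\alpha(\gamma(0,\theta))$ multiplies the $n$-particle component by $\exp(2\ii\sum_{i\leq n}\theta(x_i))$. The vectors fixed by all these operators are the multiples of $\Psi$. So the projection onto the cyclic vector $\Psi$ lies in the von Neumann algebra of $U_\alpha$, and $U_\alpha$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:su11}]
We first check that $\Psi\otimes\overline\Psi$ is cyclic for $U_{\alpha_+}\otimes\overline{U_{\alpha_-}}$. Let $F$ be orthogonal to its orbit. On the open unit ball of any finite-dimensional space of bounded measurable functions, the map $(z,w)\mapsto\la F,\mathcal E_z\otimes\overline{\mathcal E_w}\ra$ is holomorphic in $z$ and antiholomorphic in $w$. By \eqref{eq:action}, it vanishes for $z=w$. So it vanishes identically, and $F=0$. Comparing vacuum expectations, we get
\[
	U_{\alpha_+}\otimes\overline{U_{\alpha_-}}\cong U_\va,\qquad\va=(\alpha_+,\alpha_-).
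\]
By Lemma~\ref{lem:admissible}, the representations \eqref{eq:list} are exactly the $U_\va\otimes U_\vp$. They are normal by the first paragraph of Section~\ref{sec:irred}.

Give $X$ a compact metrizable topology that generates its $\sigma$-algebra. All finite measures are then Radon. The bounded Borel functions form the smallest class that contains $C(X,\R)$ and is closed under bounded pointwise limits, and the currents $\exp(fY_j)$ generate $B(X,G)$. Hence normal representations have the same intertwining operators as their restrictions to $C(X,G)_0$. In particular, a normal factor representation restricts to a factor representation, and it is determined by that restriction. All three assertions now follow from Theorem~\ref{thm:general}.
\end{proof}

\subsection{Proof of Corollaries~\ref{cor:positive} and~\ref{cor:diffuse}}

\begin{proof}[Proof of Corollary~\ref{cor:positive}]
In $U_\alpha$, the operator $H$ is the particle number plus $\alpha(X)/2$, so the energy is positive. Write $\alpha=\alpha_++\sum_xa_x\delta_x$ with $\alpha_+$ atomless and $a_x>0$. Then
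\begin{equation}\label{eq:atoms}
	U_\alpha\cong U_{\alpha_+}\otimes\bigotimes_xD_{a_x},
\end{equation}
because both sides are irreducible and have the same vacuum expectation. By Theorem~\ref{thm:su11}(b), the class of $U_\alpha$ determines $\alpha$.

Conversely, suppose that \eqref{eq:list} has positive energy. In a tensor product of two representations, the spectrum of $H$ is the closure of the sum of the two spectra. So each factor in \eqref{eq:list} has positive energy. If $\alpha_-\neq0$, then $H$ is unbounded below in $\overline{U_{\alpha_-}}$. Hence $\alpha_-=0$. Each non-trivial $\pi_x$ is some $D_{a_x}$, and \eqref{eq:summable} says that $\sum_xa_x<\infty$. Now \eqref{eq:atoms} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diffuse}]
The representation \eqref{eq:list} is diffuse if and only if all $\pi_x$ are trivial. The unitary equivalences between the three representations of \cite[Section 2.2 and Theorems 3.7, 3.9]{FJW} send $\Psi$ to the constant function. Applied to each of the two factors, they give the two models.

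The matrix $k^++k^-+2k^0$ has square zero and lower right entry $-1$. Thus $\ell(\exp(\ii t(k^++k^-+2k^0)))=\Log(1-\ii t)$, and the left side of \eqref{eq:bilateral} equals
\[
	\exp\Bigl(-\int\Log(1-\ii\varphi)\,\dd\alpha_+-\int\Log(1+\ii\varphi)\,\dd\alpha_-\Bigr).
\]
This is the characteristic functional of $\mu_+-\mu_-$.

Finally, the kernel of the surjection $B(X,G)\to B(X,SU(1,1))$ is generated by the currents $\gamma(0,2\pi)_A$. They act as the scalars $\exp(2\pi\ii(\alpha_+-\alpha_-)(A))$. Since the measures are atomless, these scalars all equal $1$ if and only if $\alpha_+=\alpha_-$.
\end{proof}

\end{document}
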